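\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
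\numberwithin{equation}{section}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\title{Minimal surfaces in the three-sphere\\ with index below twice the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed, embedded minimal surfaces of arbitrarily large genus $g$ in the round three-sphere whose Morse index and nullity add up to at most $(2-\varepsilon)g$ for a fixed $\varepsilon>0$.
This disproves the conjecture that the Lawson surface $\xi_{g,1}$, which has index $2g+3$, minimises the index in its genus.
We also show that the number of counterexamples of the same genus is unbounded.
The surfaces are assembled from doubly periodic layers, and their index is estimated by averaging over the characters of a large abelian symmetry group.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed, embedded minimal surface in the round unit sphere $\Sp^3$, with second fundamental form $\II$.
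Under a deformation with normal speed $u$, the second derivative of its area is the Jacobi form
\[
\int_\Sigma\Bigl(\abs{\nabla u}^2-(\abs{\II}^2+2)u^2\Bigr).
\]
The \emph{Morse index} $\ind(\Sigma)$ counts the negative eigenvalues of this form and the \emph{nullity} $\nul(\Sigma)$ counts the vanishing ones.
A basic question is how small the index can be when the genus $g\geq1$ is prescribed.
Exact computations have suggested an answer:
\begin{itemize}[nosep]
\item The Clifford torus has index $5$, and by Urbano \cite{Urbano} only the great spheres have smaller index.
\item The Lawson \cite{Lawson} surface $\xi_{g,1}$ has index $2g+3$ by Kapouleas and Wiygul \cite{KWindex}. Karpukhin and Schulz \cite{KS} derived this value from the genus and half of the symmetry group.
\item Kapouleas and Zou \cite{KZ} determined the index of a family of doublings of the great sphere, again in agreement with the following statement.
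\end{itemize}

\begin{conjecture}[{\cite[Conjecture~1.19]{KKMS} for (i), \cite[Conjecture~1.4]{KZ}}]\label{conj}
\leavevmode
\begin{enumerate}[nosep]
\item Every closed, embedded minimal surface of genus $g\geq1$ in $\Sp^3$ has index at least $2g+3$.
\item For each fixed integer $e\geq0$, the number of congruence classes of such surfaces with index at most $2g+3+e$ is bounded independently of $g$.
\end{enumerate}
\end{conjecture}

The purpose of this article is to disprove both assertions.
We first recall the methods which bear on the problem.

\emph{Harmonic forms} provide test functions for lower bounds, as in the work of Ros \cite{Ros} and of Ambrozio, Carlotto and Sharp \cite{ACS}.
In $\Sp^3$, Savo \cite{Savo} proved $\ind(\Sigma)\geq4+g/2$, and Carlotto \cite{Carlotto} recently improved this to $\ind(\Sigma)\geq5+\lceil2g/3\rceil$ for $g\geq2$.

\emph{Comparison with the energy} yields upper bounds, see Ejiri and Micallef \cite{EM}.
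Karpukhin and Schulz \cite{KS} made such bounds sharp for several families by treating each isotypic component of a dihedral symmetry separately.

\emph{Partitioning the Gauss image} into hemispheres is due to Montiel and Ros \cite{MR}.
It shows that a Gauss map of degree $d$ whose branch values lie on a great circle has index $2d-1$.
This applies to all finite quotients of the classical Scherk surfaces and gives two unstable directions per handle.

\emph{Quasi-periodic boundary conditions} describe the index of large covers.
Wiygul \cite{Wiygul} combined them with a Fourier analysis of the Dirichlet-to-Neumann map to study Karcher's saddle towers.
For the tower with six ends he found asymptotically more than two unstable directions per handle.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every sufficiently large integer $r$ there exists $\varepsilon>0$ with the following property.
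For every sufficiently large integer $k$ there is a closed, embedded minimal surface $M\subset\Sp^3$ of genus $g=1+4rk(2k-1)$ such that
\[
\ind(M)+\nul(M)\leq(2-\varepsilon)g.
\]
\end{theorem}

\begin{remark}
Thus Conjecture~\ref{conj}\,(i) fails by an amount proportional to the genus, and the index of an embedded minimal surface in $\Sp^3$ can be smaller than its first Betti number.
If $I(g)$ denotes the least index in genus $g$, then \cite{Carlotto} and Theorem~\ref{thm:main} give
\[
\frac23\leq\liminf_{g\to\infty}\frac{I(g)}{g}<2.
\]
We determine neither this number nor the smallest genus of a counterexample.
\end{remark}

\begin{remark}
The surfaces in Theorem~\ref{thm:main} desingularise $k$ Clifford tori through two common great circles, together with the Clifford torus equidistant from these circles.
Kapouleas and Wiygul \cite{KWtori} desingularised this configuration using singly periodic towers, with $k$ fixed and the number of handles along each circle tending to infinity; see also \cite{ChoeSoret}.
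We need a different regime, in which that number is proportional to $k$ and the local models are doubly periodic.
\end{remark}

Adding two further layers to the construction disproves Conjecture~\ref{conj}\,(ii).

\begin{theorem}\label{thm:many}
For every integer $J\geq1$ there exist $\varepsilon>0$ and infinitely many $g$ such that $\Sp^3$ contains $J$ pairwise noncongruent closed, embedded minimal surfaces of genus $g$, each satisfying $\ind+\nul\leq(2-\varepsilon)g$.
\end{theorem}

\subsection{Strategy of the proof}

Our surfaces are invariant under a finite abelian group $\Gamma$ of order comparable to the genus.
Their curvature concentrates along finitely many parallel tori.
After rescaling, the layer along the central torus converges to one of Karcher's toroidal half-plane layers $\cK$, and the other layers converge to doubly periodic Scherk surfaces.

As in \cite{KS}, we estimate each isotypic component of the Jacobi form on its own.
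The difference is that we are interested in the \emph{mean value} of the isotypic index over all characters of $\Gamma$.
In the limit, a character becomes a quasi-periodicity condition on the model surfaces.
Two unstable directions per handle would correspond to the mean value $2$ for each Scherk layer and $4$ for $\cK$.
The bound $2$ for a Scherk layer follows from the argument of Montiel and Ros.

The main point is Proposition~\ref{prop:deficit}, which shows that the mean value for $\cK$ is less than $4$.
The surface $\cK$ resembles a row of singly periodic Scherk towers, whose interaction is measured by a small parameter $\delta$.
An isolated tower is unstable under a slow modulation of its period, and at frequency $\alpha$ this lowers the second variation by about $\alpha^2$.
In $\cK$ the neighbouring towers resist such a modulation with a stiffness of about $\delta^2$.
One unstable direction therefore disappears on a set of characters of measure about $\delta$.
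We show that additional unstable directions can only occur on a set of measure $O(\delta^2)$.

Section~\ref{sec:models} treats the model surfaces.
Section~\ref{sec:construction} contains the gluing construction.
It follows the scheme of Kapouleas \cite{Kapouleas} and is short because the surfaces contain a fine net of great circles, along which all admissible perturbations vanish.
Section~\ref{sec:index} transfers the index bounds from the models to $\Sp^3$.

\section{Isotypic index of doubly periodic minimal surfaces}\label{sec:models}

Given a Hermitian form $Q$ on a complex vector space, let $N(Q)$ be the least codimension of a subspace on which $Q$ is positive definite.
Every subspace on which $Q\leq0$ has dimension at most $N(Q)$, and $N$ is subadditive under direct sums.

\begin{definition}[Isotypic count]\label{def:count}
Let $X\subset\R^3$ be a minimal surface invariant under a lattice $2\Lambda$ of translations, and let $\chi\colon2\Lambda\to\mathrm U(1)$ be a character.
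We denote by $\cH_\chi(X)$ the space of $u\in H^1_{\mathrm{loc}}(X,\C)$ satisfying $u\circ\gamma=\chi(\gamma)u$ for all $\gamma\in2\Lambda$ and $\int_{X/2\Lambda}(\abs{\nabla u}^2+\abs{\II}^2\abs u^2)<\infty$.
We set $N_\chi(X)=N(Q)$ for the form
\[
Q(u)=\int_{X/2\Lambda}\Bigl(\abs{\nabla u}^2-\abs{\II}^2\abs u^2\Bigr)\qquad\text{on }\cH_\chi(X).
\]
\end{definition}

The Gauss map $\nu$ is conformal and pulls the round metric back to $\frac12\abs{\II}^2$ times the metric of $X$.
If it maps a domain of $X$ bijectively onto $\Omega\subset\Sp^2$, then $u$ corresponds to a function in $H^1(\Omega)$, and the domain contributes
\[
Q_\Omega(u)=\int_\Omega\bigl(\abs{\nabla u}^2-2\abs u^2\bigr)
\]
to $Q(u)$.
The Neumann eigenvalues of a hemisphere are $0,2,2,6,\ldots$, and the eigenvalue $2$ belongs to the linear functions which vanish at its centre.
We also use the following consequence of Fourier expansion: if $f(\varsigma+2)=\omega f(\varsigma)$ with $\abs\omega=1$, then
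\begin{equation}\label{eq:wirtinger}
\abs{\omega-1}^2\int_0^2\abs f^2\leq4\int_0^2\abs{f'}^2.
\end{equation}

\subsection{Scherk surfaces}

Given $\abs c<1$, equip $\R^3$ with the flat metric $d\xi^2+2c\,d\xi\,d\eta+d\eta^2+dt^2$.
Scherk's doubly periodic surface is
\[
\cS=\{e^t\sin\xi=\sin\eta\}.
\]
It contains the vertical lines over $\Lambda=(\pi\Z)^2$.
These lines divide it into \emph{pieces}, which are the graphs of $t=\log(\sin\eta/\sin\xi)$ over the open cells of $\Lambda$ where $\sin\xi\sin\eta>0$.
Minimality follows from $t_{\xi\xi}=1+t_\xi^2$, $t_{\eta\eta}=-(1+t_\eta^2)$ and $t_{\xi\eta}=0$.
Since $(t_\xi,t_\eta)=(-\cot\xi,\cot\eta)$, the Gauss map takes each piece diffeomorphically onto an open hemisphere.

The surface converges exponentially to the planes $\{\xi\in\pi\Z\}$ as $t\to\infty$ and to the planes $\{\eta\in\pi\Z\}$ as $t\to-\infty$.
The quotient $\cS/2\Lambda$ consists of two pieces and four lines, so its Euler characteristic is $-2$.

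\begin{lemma}\label{lem:scherk}
If $\chi(2\pi,0)\neq1$ and $\chi(0,2\pi)\neq1$, then $N_\chi(\cS)\leq2$.
\end{lemma}

\begin{proof}
Require $u\in\cH_\chi(\cS)$ to have mean value zero on each of the two hemispheres.
Then $Q(u)\geq0$, and equality implies that on each piece $u=\langle a,\nu\rangle$ for a horizontal vector $a\in\C^3$.
By \eqref{eq:wirtinger}, $u$ is square integrable on the ends of $\cS/2\Lambda$.
Each piece contains strips of infinite area asymptotic to both families of planes.
Hence $a$ is orthogonal to both of their normals, and $a=0$.
\end{proof}

\subsection{Half-plane layers}

Given $0<\delta<\pi/2$, let $b\colon\R\to\R$ solve
\begin{equation}\label{eq:b}
b''=b-2\sin^2\!\delta\;b(1+b^2),\qquad b(0)=0,\qquad b'(0)=\cos\delta.
\end{equation}
Then $(b')^2=(1+b^2)\bigl(1-\sin^2\!\delta\,(1+b^2)\bigr)$.
The function $b$ is odd, increases from $-\cot\delta$ to $\cot\delta$ on $[-L/2,L/2]$, and satisfies $b(x+L)=-b(x)$, where
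\[
L=2\int_0^{\pi/2}\bigl(1-\cos^2\!\delta\,\sin^2\!\varsigma\bigr)^{-1/2}\,d\varsigma.
\]
Every $L>\pi$ arises from exactly one $\delta$, and $\delta\to0$ as $L\to\infty$.
In Euclidean coordinates $(x,y,z)$ we define
\[
\cK=\{b(x)\sinh y=\sin z\}.
\]
This is one of the toroidal half-plane layers of Karcher \cite{Karcher}, see also \cite{PRT}.
Minimal surfaces given by separable equations of this kind go back to Weingarten, see \cite{Nitsche}.
We only use the explicit equation, and Appendix~\ref{app} verifies that it defines a minimal surface.

Let $\Lambda=L\Z\times\pi\Z$ in the $(x,z)$-plane.
The surface $\cK$ contains the lines $\{(x,z)=p\}$ for $p\in\Lambda$ and the lines $\{y=0,\ z\in\pi\Z\}$, and it is invariant under the half-turns about all of them.
These lines divide it into \emph{pieces}, which are the graphs of $y=\operatorname{arsinh}(\sin z/b(x))$ over the open cells of $\Lambda$.
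As $\abs y\to\infty$, it converges exponentially to the planes $\{x\in L\Z\}$.
The quotient $\cK/2\Lambda$ has four pieces, twelve edges and four vertices, so its Euler characteristic is $-4$.

\begin{lemma}\label{lem:dirichlet}
Let $u$ be a bounded Jacobi field on $\cS$ or $\cK$ which vanishes on the lines listed above.
On $\cS$, the restriction of $u$ to each piece is a multiple of $\langle\partial_t,\nu\rangle$.
On $\cK$ we have $u=0$.
\end{lemma}

\begin{proof}
Let $P$ be a piece and $j$ the Jacobi field $\langle\partial_t,\nu\rangle$, respectively $\langle\partial_y,\nu\rangle$, which has no zeros in $P$.
Since $P$ has linear area growth, there are cutoff functions $\zeta_i\to1$ of bounded support with $\int_P\abs{\nabla\zeta_i}^2\to0$.
For $f\in C_c^\infty(P)$ we have $\int_P(\abs{\nabla f}^2-\abs{\II}^2f^2)=\int_Pj^2\abs{\nabla(f/j)}^2$.
Approximating $\zeta_iu$ by such functions and applying Fatou's lemma yields
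\[
\int_Pj^2\abs{\nabla(\zeta_iu/j)}^2\leq\int_P\Bigl(\abs{\nabla(\zeta_iu)}^2-\abs{\II}^2(\zeta_iu)^2\Bigr)=\int_Pu^2\abs{\nabla\zeta_i}^2\to0.
\]
Thus $u/j$ is constant on $P$.
On $\cK$, the function $j$ is nonzero on the open edges of $P$ in $\{y=0\}$, so the constant is zero.
\end{proof}

We need three further symmetries of $\cK$: the reflection $z\mapsto\pi-z$, the half-turn $\varrho(x,y,z)=(-x,-y,z)$, and the translation $\gamma_*$ by $(L,0,\pi)$.
Set
\[
\cK_0=\cK\cap\{\abs x\leq L/2\},\qquad W=\cK_0\cap\{y\geq0\},
\]
so that $\cK_0=W\cup\varrho W$.
Let $\nu=(\nu_1,\nu_2,\nu_3)$ be the normalised gradient of $b(x)\sinh y-\sin z$, written in polar coordinates as $\nu=(\cos\vartheta,\sin\vartheta\sin\phi,-\sin\vartheta\cos\phi)$.
The following description is proved in Appendix~\ref{app}.

\begin{lemma}[Gauss image]\label{lem:gauss}
\leavevmode
\begin{enumerate}[nosep]
\item The coordinates $(\vartheta,\phi)$ lift to a homeomorphism $W\to(0,\pi/2]\times\R$ which is a diffeomorphism in the interior.
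The maps $z\mapsto z+2\pi$ and $z\mapsto\pi-z$ correspond to $\phi\mapsto\phi+2\pi$ and $\phi\mapsto\pi-\phi$.
\item The segment $\{y=z=0\}$ of $\partial W$ corresponds to $\abs\phi\leq\pi/2-\delta$, and $\varrho$ acts on it by $\phi\mapsto-\phi$.
The translation $\gamma_*$ maps the arc $\abs{\phi+\pi/2}\leq\delta$ of $\partial W$ to the arc $\abs{\phi-\pi/2}\leq\delta$ by $\phi\mapsto\phi+\pi$.
\item The Gauss map takes $\cK\cap\{\abs x<L/2,\ \abs z<\pi/2\}$ diffeomorphically onto the slit hemisphere
\[
\Omega=\{\nu_3<0\}\setminus\{\nu_1=0,\ \abs{\nu_2}\geq\cos\delta\}.
\]
The part of this domain in $W$ corresponds to $\abs\phi<\pi/2$.
Its boundary curves in $\{z=\pm\pi/2\}$ correspond to the arcs of the equator $\{\nu_3=0\}$ where $\pm\nu_1\nu_2>0$.
\end{enumerate}
\end{lemma}

\subsection{The index deficit}

\begin{proposition}[Index deficit]\label{prop:deficit}
There are constants $\delta_0,c_0,C_0>0$ with the following property.
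Let $\delta\leq\delta_0$ and let $\chi$ be a character of $2\Lambda$ with $\chi(0,2\pi)=e^{2\pi i\alpha}$, where $0<\abs\alpha\leq1/2$.
Then
\[
N_\chi(\cK)\leq
\begin{cases}
8&\text{in all cases,}\\
4&\text{if }\abs\alpha\geq C_0\delta^2,\\
3&\text{if }C_0\delta^2\leq\abs\alpha\leq c_0\delta.
\end{cases}
\]
\end{proposition}

By complex conjugation we may assume $\alpha>0$.
Throughout this subsection, $\delta$ is sufficiently small and $c,C$ denote positive constants independent of $\delta$ and $\alpha$.
Let $E_\alpha$ be the space of functions on $\cK_0$ which satisfy $u(x,y,z+2\pi)=e^{2\pi i\alpha}u(x,y,z)$ and have finite $H^1$-norm over one period in the Gauss metric.
No condition is imposed along $\{\abs x=L/2\}$.
We write $Q_0$ and $Q_W$ for the Jacobi form integrated over one period of $\cK_0$ and of $W$.
The space $E_\alpha$ is the $Q_0$-orthogonal sum of its $\varrho$-even and $\varrho$-odd parts, and $Q_0=2Q_W$ on each of them.

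We begin with the Dirichlet-to-Neumann form of $W$, in the spirit of \cite{Wiygul}.

\begin{lemma}\label{lem:fourier}
Let $u\in E_\alpha$ have the trace $\sum_{j\in\Z}h_je^{i(j+\alpha)\phi}$ on $\partial W$, and set $D(\mu)=\abs\mu-1/\abs\mu$.
Then
\[
Q_W(u)\geq2\pi\sum_{j\in\Z}D(j+\alpha)\abs{h_j}^2.
\]
If the trace vanishes and $Q_W(u)=0$, then $u=0$ on $W$.
In particular, $Q_W(u)>0$ whenever $h_0=h_{-1}=0$ and $u|_W\neq0$.
\end{lemma}

\begin{proof}
Write $u=\sum_ju_j(\vartheta)e^{i(j+\alpha)\phi}$ and $\mu=\abs{j+\alpha}>0$.
The positive function $U=(\mu+\cos\vartheta)\tan^\mu(\vartheta/2)$ solves $U''+\cot\vartheta\,U'-\mu^2U/\sin^2\vartheta+2U=0$ and satisfies $U'/U=D(\mu)$ at $\vartheta=\pi/2$.
Integration by parts gives
\[
\int_0^{\pi/2}\Bigl(\abs{u_j'}^2+\frac{\mu^2\abs{u_j}^2}{\sin^2\vartheta}-2\abs{u_j}^2\Bigr)\sin\vartheta\,d\vartheta
=D(\mu)\abs{h_j}^2+\int_0^{\pi/2}U^2\abs{(u_j/U)'}^2\sin\vartheta\,d\vartheta.
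\]
There is no boundary term at $\vartheta=0$, because finite energy forces $u_j\to0$ along a sequence.
The claims follow by summation, since $D(j+\alpha)>0$ for $j\notin\{0,-1\}$.
\end{proof}

For a function $f$ on an interval $I$ of length $\delta$ we use the seminorm
\[
[f]_I^2=\int_I\int_I\frac{\abs{f(t)-f(t')}^2}{\abs{t-t'}^2}\,dt\,dt'.
\]
It satisfies $[f]_I\leq\delta\sup\abs{f'}$, with equality for affine $f$, and it is bounded by the $H^{1/2}$-norm on any larger interval.
Let $I_\pm$ denote the arcs $\pm\pi/2<\phi<\pm\pi/2+\delta$ of $\partial W$.

\begin{lemma}[Odd functions]\label{lem:odd}
There is a constant $C_0$ such that for $\alpha\geq C_0\delta^2$ the form $Q_0$ is positive definite on the $\varrho$-odd functions $u\in E_\alpha$, and these satisfy
\[
[u]_{I_+}^2+[u]_{I_-}^2\leq CQ_0(u).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gauss}\,(iii) we may regard $f_0=u$ and $f_1(x,y,z)=u(x,y,\pi-z)$ as functions on $\Omega$.
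Then $Q_0(u)=Q_\Omega(f_0)+Q_\Omega(f_1)$, and on the equator
\begin{equation}\label{eq:matching}
f_1=f_0\ \text{ where }\nu_1\nu_2>0,\qquad f_1=e^{2\pi i\alpha}f_0\ \text{ where }\nu_1\nu_2<0.
\end{equation}
Since $u$ is odd, $f_0$ and $f_1$ have mean value zero.
For $j\in\{0,1\}$ we decompose
\[
f_j=\lambda_j+w_j,\qquad\lambda_j=a_j\nu_1+a_j'\nu_2,
\]
with $w_j$ orthogonal to $1,\nu_1,\nu_2$ in $L^2(\Omega)$.
Set $R^2=\nm{w_0}_{H^1(\Omega)}^2+\nm{w_1}_{H^1(\Omega)}^2$.
Up to an arc, $\Omega$ is the union of the two lunes $\{\nu_3<0,\ \pm\nu_1>0\}$.
These are Lipschitz domains independent of $\delta$, and we apply Rellich's theorem and the trace theorem on them.

\emph{Claim 1.} $Q_0(u)\geq cR^2-C\delta^2(\abs{a_0}^2+\abs{a_1}^2)$.

First, $Q_\Omega(w)\geq c\nm w_{H^1}^2$ for all $w$ orthogonal to $1,\nu_1,\nu_2$.
Otherwise there would be a sequence of such functions with $\delta\to0$, $\nm w_{H^1}=1$ and $\limsup Q_\Omega(w)\leq0$.
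A subsequential weak limit has no jump across $\{\nu_1=0\}$, so it lies in $H^1$ of the hemisphere.
It is orthogonal to $1,\nu_1,\nu_2$ and has nonpositive Jacobi form, hence it vanishes.
Then $w\to0$ in $L^2$ and $Q_\Omega(w)\to1$, a contradiction.

Next, $\Delta\lambda_j+2\lambda_j=0$, and the normal derivative of $\lambda_j$ vanishes on the equator and equals $\pm a_j$ on the two sides of each slit.
Therefore $Q_\Omega(\lambda_j)=0$, and the mixed term $Q_\Omega(\lambda_j,w_j)$ is bounded by $\abs{a_j}$ times the $L^1$-norm of the jump of $w_j$ across the slits.
This norm is at most $C\delta\nm{\nabla w_j}_{L^2}$, by the trace and Poincar\'e inequalities on the connected slit half-discs of radius $2\delta$ around $(0,\pm1,0)$, rescaled to unit size.
Claim~1 follows.

\emph{Claim 2.} $\alpha(\abs{a_j}+\abs{a_j'})\leq CR$.

The functions $\nu_1,\nu_2$ are linearly independent on each arc in \eqref{eq:matching}.
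The trace inequality thus bounds the coefficients of both $\lambda_1-\lambda_0$ and $\lambda_1-e^{2\pi i\alpha}\lambda_0$ by $CR$.
Subtracting proves Claim~2.

\emph{Claim 3.} $\alpha\abs{a_j}^2\leq CR^2$.

Consider one period of the region $\{\vartheta<\alpha\}\subset W$.
It consists of a half-disc around $(1,0,0)$ in each of the two copies of $\Omega$.
In the notation of Lemma~\ref{lem:fourier}, each Fourier mode satisfies
\[
\int_0^\alpha\Bigl(\abs{u_l'}^2+\frac{\mu^2\abs{u_l}^2}{\sin^2\vartheta}\Bigr)\sin\vartheta\,d\vartheta\geq2\mu\int_0^\alpha\abs{u_l}\abs{u_l'}\,d\vartheta\geq\alpha\abs{u_l(\alpha)}^2,
\]
where $\mu=\abs{l+\alpha}\geq\alpha$.
Summing over $l$ and using Claim~2 gives
\[
\alpha\int_{\{\vartheta=\alpha\}}\abs u^2\,d\phi\leq\int_{\{\vartheta<\alpha\}}\abs{\nabla u}^2\leq2R^2+C\alpha^2\sum_{j}\bigl(\abs{a_j}^2+\abs{a_j'}^2\bigr)\leq CR^2.
\]
On $\{\vartheta=\alpha\}$ we have $\abs{\lambda_j}\geq\abs{a_j}\cos\alpha-\alpha\abs{a_j'}$.
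Integrating along meridians yields $\int_{\{\vartheta=\alpha\}}\abs{w_j}^2\,d\phi\leq C\abs{\log\alpha}R^2$.
Since $\alpha\abs{\log\alpha}$ is bounded, these estimates and Claim~2 prove Claim~3.

Claims~1 and~3 give $Q_0(u)\geq(c-C\delta^2/\alpha)R^2\geq cR^2/2$ if $C_0$ is large.
By Claim~2, $R=0$ implies $u=0$.
Finally, each arc $I_\pm$ lies in the boundary of a lune.
On it $\nu_1=0$ and $\nu_2=\sin\phi$, whose derivative there is at most $\delta$ in modulus.
Hence $[u]_{I_\pm}\leq\delta^2\max_j\abs{a_j'}+CR\leq C(\delta^2/\alpha+1)R\leq CR$.
\end{proof}

The next lemma uses the coupling between neighbouring copies of $\cK_0$.

\begin{lemma}[Even functions and the coupling]\label{lem:gain}
There is a constant $c_0>0$ with the following property.
Let $C_0\delta^2\leq\alpha\leq c_0\delta$, and let $\abs\omega=1$ with $\abs{e^{i\pi\alpha}+\omega}\geq1$.
Suppose that $0\neq u\in E_\alpha$ satisfies
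\begin{equation}\label{eq:coupling}
u(\phi+\pi)=\omega u(\phi)\qquad\text{on }I_-,
\end{equation}
and that the Fourier coefficient $h_0$ of its even part vanishes.
Then $Q_0(u)>0$.
\end{lemma}

\begin{proof}
Let $u=u_{\mathrm e}+u_{\mathrm o}$ be the decomposition into even and odd parts.
The trace of $u_{\mathrm e}$ on $\partial W$ has the form
\[
h(\phi)=e^{i\alpha\phi}\bigl(A\cos\phi+B\sin\phi+w(\phi)\bigr),
\]
where the $2\pi$-periodic function $w$ only has frequencies $\abs j\geq2$.
Let $\nm w$ denote its $H^{1/2}$-norm.
We have $h_{\pm1}=(A\mp iB)/2$ and $D(\alpha\pm1)=\pm2\alpha+O(\alpha^2)$, while $D(j+\alpha)\geq c\abs j$ for $\abs j\geq2$.
Lemma~\ref{lem:fourier} therefore gives
\[
Q_0(u_{\mathrm e})\geq c\nm w^2-C\alpha\abs A\abs B-C\alpha^2(\abs A^2+\abs B^2).
\]
By Lemma~\ref{lem:gauss}\,(ii), $h(\phi)=h(-\phi)$ for $\abs\phi<\pi/4$, that is,
\[
2iA\sin(\alpha\phi)\cos\phi+2B\cos(\alpha\phi)\sin\phi=e^{-i\alpha\phi}w(-\phi)-e^{i\alpha\phi}w(\phi).
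\]
Taking $L^2$-norms shows
\begin{equation}\label{eq:B}
\abs B\leq C(\nm w+\alpha\abs A).
\end{equation}
Since $\alpha$ is small, it follows that
\begin{equation}\label{eq:even}
Q_0(u_{\mathrm e})\geq c\nm w^2-C\alpha^2\abs A^2.
\end{equation}

It remains to control $A$.
For $0<t<\delta$, the expression $h(\pi/2+t)-\omega h(-\pi/2+t)$ equals
\[
\bigl(e^{i\pi\alpha/2}+\omega e^{-i\pi\alpha/2}\bigr)e^{i\alpha t}(B\cos t-A\sin t)
\]
plus terms involving $w$, whose seminorm on $(0,\delta)$ is at most $C\nm w$.
By \eqref{eq:coupling}, the same expression equals $\omega u_{\mathrm o}(-\pi/2+t)-u_{\mathrm o}(\pi/2+t)$, whose seminorm is at most $CQ_0(u_{\mathrm o})^{1/2}$ by Lemma~\ref{lem:odd}.
The constant in parentheses has modulus at least $1$.
Moreover $[e^{i\alpha t}\sin t]_{(0,\delta)}\geq\delta/2$ and $[e^{i\alpha t}\cos t]_{(0,\delta)}\leq\delta$.
Using \eqref{eq:B} to eliminate $B$, we obtain
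\begin{equation}\label{eq:A}
\delta^2\abs A^2\leq C\bigl(\nm w^2+Q_0(u_{\mathrm o})\bigr).
\end{equation}
Together with \eqref{eq:even} this yields
\[
Q_0(u)=Q_0(u_{\mathrm e})+Q_0(u_{\mathrm o})\geq\bigl(c-C\alpha^2/\delta^2\bigr)\bigl(\nm w^2+Q_0(u_{\mathrm o})\bigr),
\]
and the first factor is positive if $c_0$ is small.
If $Q_0(u)=0$, then $w=0$ and $u_{\mathrm o}=0$.
In that case $h=0$ by \eqref{eq:A} and \eqref{eq:B}, and $u_{\mathrm e}=0$ by Lemma~\ref{lem:fourier}, contrary to $u\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deficit}]
Composition with $\gamma_*$ preserves $\cH_\chi(\cK)$ and $Q$, and its square is a scalar because $\gamma_*^2\in2\Lambda$.
Hence $\cH_\chi(\cK)$ is the $Q$-orthogonal sum of two eigenspaces with opposite eigenvalues of modulus one.
The eigenspace with eigenvalue $\omega$ injects into $E_\alpha$ by restriction.
Its elements satisfy $Q=2Q_0$ and, by Lemma~\ref{lem:gauss}\,(ii), condition \eqref{eq:coupling}.

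On either eigenspace, Lemma~\ref{lem:fourier} makes $Q$ positive definite under the four conditions that $h_0$ and $h_{-1}$ vanish for both the even and the odd part.
If $\alpha\geq C_0\delta^2$, the two conditions on the odd part are unnecessary by Lemma~\ref{lem:odd}.
Finally, at least one of the two eigenvalues satisfies $\abs{e^{i\pi\alpha}+\omega}\geq1$.
If also $\alpha\leq c_0\delta$, a single condition suffices on that eigenspace by Lemma~\ref{lem:gain}.
\end{proof}

\section{Minimal surfaces with doubly periodic layers}\label{sec:construction}

\subsection{Coordinates and symmetry group}

Fix coprime positive integers $q<r$ and set
\[
L=\pi r/q,\qquad\Lambda=L\Z\times\pi\Z.
\]
Let $\cK$ be the half-plane layer with this value of $L$.
Given a large integer $k$, we set $n=2rk$ and parametrise $\Sp^3\subset\C^2$ by
\[
(x,z,s)\mapsto\bigl(e^{i(z-x)/n}\cos s,\ e^{i(z+x)/n}\sin s\bigr),\qquad(x,z)\in\R^2,\quad0\leq s\leq\pi/2.
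\]
Unless stated otherwise, \emph{$\Sp^3$ carries the round metric multiplied by $n^2$} from now on.
With $y=n(s-\pi/4)$ this metric is
\begin{equation}\label{eq:metric}
dy^2+dx^2+dz^2-2\cos(2s)\,dx\,dz.
\end{equation}
It is Euclidean at $s=\pi/4$.
At level $s$, the length of a vector $v=(x,z)$ is given by
\[
\abs v_s^2=(x-z)^2+4xz\sin^2s.
\]

The period lattice of the parametrisation is spanned by $\pi n(\pm1,1)$ and is contained in $2\Lambda$.
The quotient $\Gamma$ of $2\Lambda$ by the period lattice acts isometrically on $\Sp^3$, freely on $\{0<s<\pi/2\}$, and
\begin{equation}\label{eq:order}
\abs\Gamma=\frac{2\pi^2n^2}{4\pi L}=2qrk^2.
\end{equation}
Let $G$ be generated by $\Gamma$, by complex conjugation $(x,y,z)\mapsto(-x,y,-z)$, and by $\sigma(x,y,z)=(x,-y,-z)$, which is the isometry $(z_1,z_2)\mapsto(\bar z_2,\bar z_1)$ of $\C^2$.
The group $G$ contains the half-turns about the geodesics $\{(x,z)=p\}$ for $p\in\Lambda$ and $\{y=0,\ z\in\pi\Z\}$.
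We call these geodesics the \emph{axes}.

Given a primitive vector $v\in\Lambda$, the components of
\[
\Pi(v)=\{(x,z)\in\Lambda+\R v\}
\]
are called \emph{sheets}.
They are minimal.
Indeed, the half-turn about the $s$-line through any point of a sheet preserves the sheet and reverses its normal.
For $v_0=\pi r(1,1)$ we have $\Pi(v_0)=\{z-x\in(\pi/q)\Z\}$.
In $\{s\leq\pi/4\}$ this is the disjoint union of $2qn$ totally geodesic discs centred on the circle $\{s=0\}$.

\begin{definition}[Chains]\label{def:chain}
A \emph{chain} is a sequence $v_0,\ldots,v_m\in\Lambda$ with $v_0=\pi r(1,1)$ and $v_m=(0,\pi)$, together with levels $0<s_1<\cdots<s_m<\pi/4$, such that for $1\leq j\leq m$ the pair $v_{j-1},v_j$ is a basis of $\Lambda$ and $s\mapsto\abs{v_j}_s-\abs{v_{j-1}}_s$ has a simple zero at $s_j$.
\end{definition}

\begin{example}\label{ex:chains}
Since $\abs v_s^2$ is an affine function of $\sin^2s$, the following are readily seen to be chains.
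\begin{enumerate}
\item If $q=1$, take $m=1$ and $\sin s_1=1/(2r)$.
\item If $q\geq2$ and $r=\ell q+1$ with an integer $\ell\geq1$, take $m=2$, $v_1=(L,\pi\ell)$ and
\[
4\sin^2s_1=\frac1{qr(qr-\ell)},\qquad4\sin^2s_2=\frac{q^2-1}{qr\ell}<\frac1{\ell^2}.
\]
In the standard basis of $\Lambda$ the three vectors are $(q,r)$, $(1,\ell)$ and $(0,1)$.
\end{enumerate}
\end{example}

We fix a chain.
In this section and the next, constants may depend on $q$, $r$ and the chain, but not on $k$, which is assumed to be sufficiently large.

\subsection{Initial surfaces}

Let $\tau\in\R^m$ satisfy $\abs{\tau_j}\leq n^{-2/3}$ for all $j$.
Near the level $s_j$ we use the coordinates $(\xi,\eta,t)$ defined by
\[
(x,z)=\frac{\xi v_{j-1}+\eta v_j}{\pi},\qquad t=\frac{\pi n(s-s_j-\tau_j)}{\abs{v_j}_{s_j}}.
\]
With its coefficients frozen at $s=s_j$, the metric \eqref{eq:metric} is a constant multiple of $d\xi^2+2c_j\,d\xi\,d\eta+d\eta^2+dt^2$ for some $\abs{c_j}<1$.

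Set $T=n^{1/4}$.
Let $\zeta$ be an even cutoff function with derivatives bounded independently of $k$, equal to $1$ on $[0,T-1]$ and to $0$ on $[T,\infty)$.
The \emph{initial surface} $M_\tau$ is the $\sigma$-invariant surface given in $\{s\leq\pi/4\}$ by
\begin{align*}
\sin\eta&=\zeta(t)e^{t}\sin\xi&&\text{for }-T\leq t\leq0\text{ in the $j$th layer},\\
\sin\xi&=\zeta(t)e^{-t}\sin\eta&&\text{for }0\leq t\leq T\text{ in the $j$th layer},\\
b(x)\sinh y&=\zeta(y)\sin z&&\text{for }\abs y\leq T,
\end{align*}
by $\Pi(v_0)$ below the first layer, and by $\Pi(v_j)$ between the $j$th layer and the next one.
These definitions match because the $j$th layer ends in $\Pi(v_{j-1})$ and $\Pi(v_j)$, while the central layer ends in $\Pi(v_m)$.
Thus $M_\tau$ is a smooth, closed, connected, embedded, $G$-invariant surface which contains all the axes.
It has $2m$ Scherk layers and one central layer.

\begin{lemma}\label{lem:initial}
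The surfaces $M_\tau$ have uniformly bounded geometry and tubular neighbourhoods of uniform width.
Every point of $M_\tau$ is within a uniformly bounded intrinsic distance of an axis.
The mean curvature satisfies $\nm H_{C^{0,1/2}}\leq Cn^{-2/3}$, and the genus is
\begin{equation}\label{eq:genus}
g=1+4qrk\bigl((m+1)k-1\bigr).
\end{equation}
\end{lemma}

\begin{proof}
In each layer, the metric differs from the frozen one by $O(\abs\tau+T/n)=O(n^{-2/3})$ in every $C^l$-norm, and the surface differs from its model by $O(e^{-T})$.
Outside the layers, $M_\tau$ consists of minimal sheets with curvature $\abs{\II}=O(1/n)$.
At level $s$, adjacent sheets of $\Pi(v_j)$ are at distance $\pi L\sin(2s)/\abs{v_j}_s$.
This is bounded from below on the relevant range, also for $j=0$ since $\abs{v_0}_s=2\pi r\sin s$.
Consecutive axes on a sheet are at distance $\abs{v_j}_s\leq C$.
This proves all claims except the last.

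The surface is obtained by joining $4qn$ discs, a number of annuli, and the layers along circles.
Each layer is a $\abs\Gamma$-fold cover of a truncation of $\cS/2\Lambda$ or $\cK/2\Lambda$.
Hence $2-2g=4qn-(4m+4)\abs\Gamma$, and \eqref{eq:genus} follows from \eqref{eq:order}.
\end{proof}

\subsection{Perturbation to minimality}

Let $\nu$ be a unit normal along $M_\tau$, depending continuously on $\tau$.
We call a real function $u$ on $M_\tau$ \emph{equivariant} if the vector field $u\nu$ is $G$-invariant.
Such functions vanish on the axes.
The linearised mean curvature operator is
\[
\cL=\Delta+\abs{\II}^2+2n^{-2}.
\]
Fix a smooth function $\zeta_0\geq0$, not identically zero and supported in $(-1,1)$.
Let $Z_j$ be the equivariant function which equals $\zeta_0(t)\langle\partial_t,\nu\rangle$ on the $j$th layer and vanishes outside this layer and its image under $\sigma$.

\begin{lemma}\label{lem:linear}
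For every equivariant $f\in C^{0,1/2}(M_\tau)$ there are a unique $\mu\in\R^m$ and a unique equivariant $u\in C^{2,1/2}(M_\tau)$, orthogonal in $L^2$ to $Z_1,\ldots,Z_m$, such that
\[
\cL u=f+\sum_{j=1}^m\mu_jZ_j.
\]
They satisfy $\nm u_{C^{2,1/2}}+\abs\mu\leq C\nm f_{C^{0,1/2}}$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimate.
Schauder estimates hold uniformly by Lemma~\ref{lem:initial}.
If the estimate failed, there would thus be a sequence of solutions with $k\to\infty$, $\sup\abs u+\abs\mu=1$ and $\nm f_{C^{0,1/2}}\to0$, bounded in $C^{2,1/2}$.
We pass to subsequential limits.

In the $j$th layer we obtain a function $u$ on $\cS$ which is bounded in $C^2$, vanishes on the vertical lines, and solves $\Delta u+\abs{\II}^2u=\mu_j\zeta_0\langle\partial_t,\nu\rangle$.
The Jacobi field $\langle\partial_t,\nu\rangle$ also vanishes on these lines and decays exponentially along with its gradient.
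Multiplying by it and integrating by parts over a piece gives $\mu_j=0$.
By Lemma~\ref{lem:dirichlet}, $u$ is a multiple of $\langle\partial_t,\nu\rangle$ on each piece.
Since $G$ permutes the pieces transitively, orthogonality to $Z_j$ forces $u=0$.
In the central layer the limit vanishes directly by Lemma~\ref{lem:dirichlet}.

Hence $\sup\abs u\to1$, and the points where the supremum is attained diverge from all layers.
Centring at these points, we obtain a bounded harmonic function on a plane which has modulus $1$ at the origin.
It is constant by Liouville's theorem.
However, it has a zero, because there is an axis at bounded distance.
This is a contradiction.
\end{proof}

\begin{proposition}[Existence]\label{prop:existence}
For every sufficiently large $k$ there exist $\tau$ as above and an equivariant function $u$ on $M_\tau$ with $\nm u_{C^{2,1/2}}\leq Cn^{-2/3}$, whose normal graph $M_k$ is a closed, embedded, $G$-invariant minimal surface of genus \eqref{eq:genus}.
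\end{proposition}

\begin{proof}
Let $H(u)$ be the mean curvature of the normal graph of a small equivariant function $u$, pulled back to $M_\tau$.
It is equivariant, and by bounded geometry
\[
H(u)=H(0)+\cL u+E(u),\qquad\nm{E(u)-E(u')}_{C^{0,1/2}}\leq C\bigl(\nm u+\nm{u'}\bigr)\nm{u-u'},
\]
where $E(0)=0$ and the norms on the right are those of $C^{2,1/2}$.
By Lemmata~\ref{lem:initial} and~\ref{lem:linear} and the contraction principle, for every $\tau$ we obtain a solution of
\[
H(u)=\sum_{j=1}^m\mu_j(\tau)Z_j,\qquad\nm u_{C^{2,1/2}}\leq Cn^{-2/3}.
\]
It depends continuously on $\tau$, and its graph $M'$ is embedded by Lemma~\ref{lem:initial}.

To determine the sign of $\mu_j(\tau)$, let $F=(M'\cap\{\abs t\leq T+1\})/\Gamma$ in the $j$th layer, with unit normal $\nu'$ and outward conormal $\eta'$.
The unit vector field $Y=\partial_y$ satisfies $\abs{\nabla Y}\leq C/n$ there, and $F$ has area at most $CT$.
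The first variation formula gives
\begin{equation}\label{eq:flux}
\mu_j(\tau)\int_FZ_j\langle Y,\nu'\rangle=\int_{\partial F}\langle Y,\eta'\rangle+O(n^{-3/4}).
\end{equation}
The integral on the left converges to a positive number as $k\to\infty$.

The upper boundary of $F$ consists of two closed curves.
Each is a periodic graph with slope $O(n^{-2/3})$ over a segment $2v_j$, and along it $\langle Y,\nu'\rangle=O(n^{-2/3})$.
Both the length and the factor $\langle Y,\eta'\rangle$ deviate from their unperturbed values only quadratically.
The upper boundary therefore contributes $4\abs{v_j}_s+O(n^{-4/3})$, where $s=s_j+\tau_j+O(n^{-3/4})$.
Likewise, the lower boundary contributes $-4\abs{v_{j-1}}_s+O(n^{-4/3})$ at such a level $s$.
By Definition~\ref{def:chain}, the right hand side of \eqref{eq:flux} equals $e_j\tau_j+O(n^{-3/4})$ for a constant $e_j\neq0$.

Consequently, $\mu_j$ has opposite signs on the two faces $\tau_j=\pm n^{-2/3}$ of the cube of parameters.
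By the Poincar\'e--Miranda theorem, $\mu_1,\ldots,\mu_m$ have a common zero.
\end{proof}

We identify $M_k$ with $M_\tau$ by means of the graph.
Let $d$ be $n$ times the distance of $s$ from the set of levels $s_j+\tau_j$, $\pi/2-s_j-\tau_j$ and $\pi/4$.
Let $V=\abs{\II}^2+2n^{-2}$ be the potential of the Jacobi operator of $M_k$.
The following properties are immediate from Proposition~\ref{prop:existence} and the exponential convergence of the models to their asymptotic planes.

\begin{corollary}\label{cor:geometry}
There are constants $\kappa,d_0>0$ such that the following hold.
\begin{enumerate}[nosep]
\item For every fixed $D$, the lift of $M_k\cap\{d\leq D\}$ to the coordinates $(x,y,z)$ converges in $C^2$, after recentring each layer, to the corresponding truncations of $\cK$ and of $2m$ Scherk surfaces.
\item $V\leq C(e^{-\kappa d}+n^{-4/3})$.
\item $M_k\cap\{d\geq d_0\}$ is mapped onto the corresponding parts of the sheets by a $\Gamma$-equivariant, uniformly bi-Lipschitz map which preserves $d$.
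The sheets have the metric $dy^2+\abs v_s^2\,d\varsigma^2$, where $v$ is one of the vectors $v_j$ or $\sigma v_j$, and $2v$ acts by $\varsigma\mapsto\varsigma+2$.
\end{enumerate}
\end{corollary}

\begin{remark}[Area]\label{rem:area}
At level $s$ the sheets of $\Pi(v)$ have total length $4\abs\Gamma\abs v_s$, and the layers have total area $O(T\abs\Gamma)$.
With $s_0=0$ and $s_{m+1}=\pi/4$, the area in the \emph{unit} sphere therefore satisfies
\[
\lim_{k\to\infty}\frac{\operatorname{area}(M_k)}k=8q\sum_{j=0}^m\int_{s_j}^{s_{j+1}}\abs{v_j}_s\,ds.
\]
\end{remark}

\section{Index and nullity of the layered surfaces}\label{sec:index}

We regard the characters of $\Gamma$ as characters of $2\Lambda$.
For such a character $\chi$, let $N_\chi(M_k)$ be the number of nonpositive eigenvalues of the Jacobi form
\[
Q(u)=\int\bigl(\abs{\nabla u}^2-V\abs u^2\bigr)
\]
on the complex functions satisfying $u\circ\gamma=\chi(\gamma)u$ for all $\gamma\in\Gamma$.
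All integrals in this section are taken over the quotient by $\Gamma$.
The isotypic decomposition gives
\begin{equation}\label{eq:sum}
\ind(M_k)+\nul(M_k)=\sum_\chi N_\chi(M_k).
\end{equation}

For any character of $2\Lambda$ we define
\[
\rho(\chi)=\min\bigl\{\abs{\chi(2v)-1}:v\in\{v_0,\ldots,v_m,\sigma v_0,\ldots,\sigma v_m\}\bigr\}.
\]
Each of these vectors $2v$ has order at least $ck$ in $\Gamma$.
As $\chi$ runs through the characters of $\Gamma$, the value $\chi(2v)$ is uniformly distributed over the roots of unity of that order.
In particular, for every $\epsilon>0$,
\begin{equation}\label{eq:few}
\#\{\chi:\rho(\chi)\leq\epsilon\}\leq C(\epsilon+1/k)\abs\Gamma.
\end{equation}
If $\rho(\chi)>0$ and $D\geq d_0$, then \eqref{eq:wirtinger} and Corollary~\ref{cor:geometry}\,(ii)--(iii) show that every $\chi$-isotypic function satisfies
\begin{equation}\label{eq:necks}
\int_{\{d\geq D\}}V\abs u^2\leq\frac{C(e^{-\kappa D}+n^{-4/3})}{\rho(\chi)^2}\int\abs{\nabla u}^2.
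\end{equation}

\begin{lemma}[Rough bounds]\label{lem:rough}
Every character of $\Gamma$ satisfies $N_\chi(M_k)\leq Cn^{1/3}$.
If $\rho(\chi)\geq n^{-1/2}$, then $N_\chi(M_k)\leq C(1+\abs{\log\rho(\chi)})$.
\end{lemma}

\begin{proof}
Let $d_0\leq D\leq C\log n$.
On $\{d\leq D\}$, nontrivial elements of $\Gamma$ move every point by a definite distance.
We may thus cover this set by a $\Gamma$-invariant family of balls of a small fixed radius, with overlap bounded independently of the radius, which fall into at most $CD$ orbits.
For a $\chi$-isotypic function $u$, having mean value zero on all these balls amounts to at most $CD$ linear conditions.
Since $V$ is bounded, the Poincar\'e inequality then gives
\begin{equation}\label{eq:core}
\int_{\{d\leq D\}}V\abs u^2\leq\frac14\int\abs{\nabla u}^2.
\end{equation}
If $\rho(\chi)\geq n^{-1/2}$, we choose $D=C(1+\abs{\log\rho(\chi)})$ so large that the factor in \eqref{eq:necks} is at most $1/4$.
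Then $Q(u)\geq\frac12\int\abs{\nabla u}^2$, which proves the second claim.

For arbitrary $\chi$ we choose $D$ with $e^{-\kappa D}=n^{-4/3}$, so that $V\leq Cn^{-4/3}$ on $\{d\geq D\}$.
By Corollary~\ref{cor:geometry}\,(iii), a fundamental domain of this region consists of boundedly many strips of length at most $Cn$ and bounded width.
Each is uniformly bi-Lipschitz to a planar rectangle or, for the discs, to a planar triangle.
We cut them transversally into $O(n^{1/3})$ convex parts of diameter at most $\epsilon_0n^{2/3}$.
On a convex planar domain $B$, functions of mean value zero satisfy $\int_B\abs u^2\leq\pi^{-2}\operatorname{diam}(B)^2\int_B\abs{\nabla u}^2$ by \cite{PW}.
If $\epsilon_0$ is a sufficiently small constant, $O(n^{1/3})$ further linear conditions therefore imply $\int_{\{d\geq D\}}V\abs u^2\leq\frac14\int\abs{\nabla u}^2$.
Together with \eqref{eq:core} this proves the first claim.
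\end{proof}

\begin{lemma}[Upper semicontinuity]\label{lem:semicontinuity}
Let $k_i\to\infty$, and let $\chi_i$ be characters of the corresponding groups which converge to a character $\chi$ of $2\Lambda$ with $\rho(\chi)>0$.
Then
\[
\limsup_{i\to\infty}N_{\chi_i}(M_{k_i})\leq N_\chi(\cK)+4m.
\]
\end{lemma}

\begin{proof}
Suppose that $N_{\chi_i}(M_{k_i})\geq p$ along a subsequence.
Choose $\chi_i$-isotypic functions $u_i^1,\ldots,u_i^p$ which are orthonormal for $\int V\abs u^2$ and span a space on which $Q\leq0$.
Then $\int\abs{\nabla u_i^l}^2\leq1$.
For large fixed $D$, each layer of $\{d\leq D\}$ has connected quotient and contains a fixed ball on which $V$ is bounded from below.
By the Poincar\'e inequality, the functions $u_i^l$ are bounded in $H^1$ on these quotients.

By Corollary~\ref{cor:geometry}\,(i), a subsequence converges weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$ to $\chi$-isotypic functions $u^1,\ldots,u^p$ on the disjoint union of the $2m+1$ model surfaces.
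Estimate \eqref{eq:necks} shows that no part of $\int V\abs{u_i^l}^2$ is lost in the limit.
Hence $u^1,\ldots,u^p$ are orthonormal for $\int\abs{\II}^2\abs u^2$.
By lower semicontinuity of the Dirichlet integral, $Q\leq0$ on their span.
Thus $p$ is at most the sum of the numbers $N_\chi$ of the models.
Since $\rho(\chi)>0$, each of the $2m$ Scherk surfaces contributes at most $2$ by Lemma~\ref{lem:scherk}.
\end{proof}

\begin{proposition}[Index and nullity]\label{prop:index}
Let $\delta_0,c_0,C_0$ be as in Proposition~\ref{prop:deficit}.
Suppose that $L=\pi r/q$ is so large that the corresponding parameter satisfies $\delta\leq\delta_0$ and $5C_0\delta^2<c_0\delta<1/2$.
Then the surfaces $M_k$, of genus $g_k$, satisfy
\[
\limsup_{k\to\infty}\frac{\ind(M_k)+\nul(M_k)}{g_k}\leq2-\frac{c_0\delta-5C_0\delta^2}{m+1}<2.
\]
\end{proposition}

\begin{proof}
Write $\chi(0,2\pi)=e^{2\pi i\alpha(\chi)}$ with $\abs{\alpha(\chi)}\leq1/2$, and define
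\[
B(\alpha)=
\begin{cases}
8&\text{if }\abs\alpha<C_0\delta^2,\\
3&\text{if }C_0\delta^2\leq\abs\alpha\leq c_0\delta,\\
4&\text{if }\abs\alpha>c_0\delta.
\end{cases}
\]
Fix $0<\epsilon<1/2$.
For large $k$, all characters of $\Gamma$ with $\rho(\chi)\geq\epsilon$ satisfy
\[
N_\chi(M_k)\leq4m+B(\alpha(\chi)).
\]
Otherwise we could extract a convergent sequence of counterexamples.
Its limit has $\rho\geq\epsilon$, hence $\alpha\neq0$ because $2v_m=(0,2\pi)$.
The conditions on $\alpha$ in Proposition~\ref{prop:deficit} are closed, so this would contradict Lemma~\ref{lem:semicontinuity}.

The values $\alpha(\chi)$ become equidistributed as $k\to\infty$.
Consequently,
\[
\limsup_{k\to\infty}\frac1{\abs\Gamma}\sum_{\rho(\chi)\geq\epsilon}N_\chi(M_k)\leq4m+\int_{-1/2}^{1/2}B(\alpha)\,d\alpha=4m+4-2c_0\delta+10C_0\delta^2.
\]
For the remaining characters we apply Lemma~\ref{lem:rough} and \eqref{eq:few}, dividing the range $n^{-1/2}\leq\rho<\epsilon$ dyadically.
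This gives
\[
\frac1{\abs\Gamma}\sum_{\rho(\chi)<\epsilon}N_\chi(M_k)\leq C\epsilon\abs{\log\epsilon}+Cn^{-1/2}n^{1/3}.
\]
We let $k\to\infty$ and then $\epsilon\to0$.
The claim follows from \eqref{eq:sum}, since $g_k/\abs\Gamma\to2(m+1)$ by \eqref{eq:order} and \eqref{eq:genus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Propositions~\ref{prop:existence} and~\ref{prop:index} to the chain in Example~\ref{ex:chains}\,(i), for which $q=m=1$ and $L=\pi r$.
Index and nullity are unaffected by rescaling back to the unit sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $q_1,\ldots,q_J$ be distinct primes.
By the Chinese remainder theorem there are arbitrarily large integers $p$ with $p\equiv q_i\pmod{q_i^2}$ for all $i$.
Then $r_i=p/q_i$ has the form $\ell_iq_i+1$, and $\ell_i\to\infty$ as $p\to\infty$.
For large $p$, Propositions~\ref{prop:existence} and~\ref{prop:index} apply to each of the $J$ chains given by Example~\ref{ex:chains}\,(ii).
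For every large $k$ they yield $J$ surfaces of the same genus $g=1+4pk(3k-1)$, all satisfying $\ind+\nul\leq(2-\varepsilon)g$ with a common $\varepsilon>0$ independent of $k$.

It remains to distinguish these surfaces.
In Example~\ref{ex:chains}\,(ii) the lengths $\abs{v_0}_s$ and $\abs{v_1}_s$ increase with $s$, while $\abs{v_2}_s=\pi$.
The integrands in Remark~\ref{rem:area} are therefore at most $\pi$, with equality for $s\geq s_2$.
For the $i$th family, the limit of $\operatorname{area}(M_k)/k$ thus lies between $2\pi^2q_i-8\pi q_is_2$ and $2\pi^2q_i$, where $\sin s_2<1/(2\ell_i)$.
If $p$ is large, these $J$ intervals are disjoint.
The $J$ surfaces then have different areas for all large $k$.
\end{proof}

\appendix

\section{Geometry of the half-plane layers}\label{app}

\begin{lemma}
The set $\cK$ is a smooth, embedded minimal surface.
\end{lemma}

\begin{proof}
Let $F=b(x)\sinh y-\sin z$, so that
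\begin{equation}\label{eq:gradient}
\nabla F=(b'\sinh y,\ b\cosh y,\ -\cos z).
\end{equation}
On $\cK$ we have $F_y^2+F_z^2=1+b^2>0$, hence $\cK$ is a regular level set.
Moreover, $F_{xx}=b''\sinh y$, $F_{yy}=F_{zz}=b\sinh y$ and $F_{xy}=b'\cosh y$ on $\cK$, and the other second derivatives vanish.
Substituting gives
\[
\abs{\nabla F}^2\Delta F-\nabla^2F(\nabla F,\nabla F)=\bigl((b''+b)(1+b^2)-2b(b')^2\bigr)\sinh y,
\]
which is zero by \eqref{eq:b} and its first integral.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
The interior of $W$ is the graph of $x=b^{-1}(\sin z/\sinh y)$ over the domain $\{\sinh y>\tan\delta\,\abs{\sin z}\}$.
The boundary $\partial W$ alternates between the segments $\{y=0,\ z=j\pi,\ \abs x\leq L/2\}$ for $j\in\Z$ and the arcs
\[
x=(-1)^jL/2,\qquad\sinh y=\tan\delta\,\abs{\sin z},\qquad j\pi\leq z\leq(j+1)\pi.
\]
By \eqref{eq:gradient}, $\nu_1>0$ in the interior and $\nu_1=0$ on the boundary.
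The Gauss map omits $(1,0,0)$ and tends to this point as $y\to\infty$.

On the $j$th segment, \eqref{eq:gradient} gives $\phi=j\pi+(-1)^j\arctan b(x)$, which traverses $\abs{\phi-j\pi}\leq\pi/2-\delta$.
On the arc with $j=0$ we have
\[
\cot\phi=\frac{\tan\delta\,\cos z}{\sqrt{1+\tan^2\!\delta\,\sin^2z}},
\]
so $\phi$ increases from $\pi/2-\delta$ to $\pi/2+\delta$.
The other arcs are analogous.
Hence $\nu$ maps one period of $\partial W$ homeomorphically onto the great circle $\{\nu_1=0\}$.

The quotient of $W$ by $z\mapsto z+2\pi$, together with a point at infinity, is a closed disc.
The Gauss map sends it to the hemisphere $\{\nu_1\geq0\}$ with degree $\pm1$.
Being antiholomorphic, it has local degrees of one sign, so it is a homeomorphism and has no interior branch points.
Together with the action of the symmetries on \eqref{eq:gradient}, this proves (i).
Statement (ii) follows from the formulae for $\phi$, since $\gamma_*$ reverses $\nu$.

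By \eqref{eq:gradient}, $\cos z$ and $\cos\phi$ have the same sign.
The connected set $W\cap\{\abs z<\pi/2\}$ therefore corresponds to $\abs\phi<\pi/2$.
Its interior is mapped onto the lune $\{\nu_1>0,\ \nu_3<0\}$.
Since $\nu\circ\varrho=(-\nu_1,-\nu_2,\nu_3)$, its image under $\varrho$ covers the other lune.
The two halves are joined along the segment $\{y=z=0\}$, where $\abs{\nu_2}<\cos\delta$ for $\abs x<L/2$.
Finally, $b\sinh y=\pm1$ on $\{z=\pm\pi/2\}$, which determines the sign of $\nu_1\nu_2$ there.
This proves (iii).
\end{proof}

\end{document}
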